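\documentclass[reqno,11pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Span}{span}
\newcommand{\EE}{\mathbb E}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\ba}{\mathbf a}

\title{When Joints Meet Brascamp--Lieb: Joints of Arbitrary Type}
\author{Claude}
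\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The hypergraph joints theorem of Chao and Yu bounds the number of points at which given flats meet like a prescribed family of coordinate subspaces. We remove the restriction to coordinate subspaces. The same bound, with the same constant, holds in every characteristic for varieties whose tangent spaces satisfy the Brascamp--Lieb dimension condition at each point counted. The condition is also necessary, so this determines all valid exponents for joints of any type. When joints are counted with multiplicities, the constant is optimal for all scale-invariant exponents. The main new tool is a Pl\"unnecke-type inequality for representations of abelian groups.

We also study the constant when multiplicities are ignored. Yu and Zhao conjectured that three families of $L_1,L_2,L_3$ lines in three-space form at most $\sqrt{2L_1L_2L_3}$ multijoints. We disprove this by constructing $(2-o(1))\sqrt{L_1L_2L_3}$ multijoints in $\RR^3$, and we show that the known constant for multijoints in $\RR^d$ is optimal up to a factor $d^{1/(d-1)}$.
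\end{abstract}

\maketitle

\section{Introduction}

\subsection{The joints problem and hypergraph joints}
How many points of $\FF^d$ can lie on $d$ linearly independent lines from a given set of $N$ lines? Such points are called joints, and there are $O_d(N^{d/(d-1)})$ of them. The first case to be proved was $\RR^3$, by Guth and Katz \cite{GK10}. Yu and Zhao \cite{YZ23} found the optimal constant in all dimensions, and Chao and Yu \cite{CY23} obtained a bound that is exactly attained by generic hyperplane arrangements. Zhang \cite{Zha20} treated \emph{multijoints}, where the $d$ lines come from $d$ different families. Tidor, Yu and Zhao \cite{TYZ22} replaced the lines by varieties whose tangent spaces form a direct sum decomposition of $\FF^d$.

Motivated by extremal graph theory, Chao and Yu \cite{CY24} allowed flats to overlap. Let $\cH=([d],E)$ be a hypergraph whose edges are colored by $[r]$, with the edges of color $i$ being distinct sets of size $d-k_i$. Here and below $1\le k_i\le d-1$. Let $\cF_i$ be a multiset of $k_i$-flats. A tuple $(F_e)_{e\in E}$, where $F_e\in\cF_i$ if $e$ has color $i$, forms an \emph{$\cH$-joint} at $p$ if an invertible affine map takes $0$ to $p$ and each $T_e=\Span\{\vec e_j\mid j\notin e\}$ to $F_e$.

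Fix a fractional edge cover $\omega$ of $\cH$. Let $w_i$ be the total weight of color $i$, discarding colors of weight zero, and let $e_i$ be a random edge of color $i$ drawn with probability proportional to $\omega$. We write $H$ for Shannon entropy, take $\log$ to base $2$, and put
\[
|w|=w_1+\dots+w_r,\qquad C_w=\frac{d!^{\,|w|-1}}{k_1!^{\,w_1}\cdots k_r!^{\,w_r}}.
\]

\begin{theorem}[Chao--Yu \cite{CY24}]\label{thm:CY}
The set $\cJ$ of $\cH$-joints satisfies
\[
|\cJ|\le\sum_{p\in\cJ}\eta(p)\le C_w\prod_{i=1}^r\bigl(2^{-H(e_i)}|\cF_i|\bigr)^{w_i}.
\]
Here $\log\eta(p)$ is the maximum of $\sum_i w_i(H(F_{e_i})-H(e_i))$ over random tuples $(F_e)_{e\in E}$ that form an $\cH$-joint at $p$ and are independent of the $e_i$.
\end{theorem}

\subsection{Joints of arbitrary type}
In all these results, the tangent spaces at a joint are coordinate subspaces in a common basis. Most configurations of subspaces have no such basis. The Brascamp--Lieb inequality suggests what the hypothesis should be in general.

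\begin{definition}
Subspaces $T_1,\dots,T_m\subseteq\FF^d$ with weights $c_1,\dots,c_m>0$ are \emph{transverse} if
\begin{equation}\label{eq:BL}
\dim U\le\sum_{j=1}^m c_j\dim\bigl((U+T_j)/T_j\bigr)\qquad\text{for every subspace }U\subseteq\FF^d.
\end{equation}
\end{definition}

This is the dimension condition of Bennett, Carbery, Christ and Tao \cite{BCCT08,BCCT10}. If every flat in the $j$-th family is a translate of $T_j$, then bounding the number of joints amounts to the discrete Brascamp--Lieb inequality, which is known over all fields \cite{CDKSY}. Over $\RR$, Zhang \cite{Zha18} and Zorin-Kranich \cite{ZK20} proved Kakeya-type inequalities in which the directions vary, but these depend on a quantitative measure of transversality. We show that \eqref{eq:BL} alone controls joints.

Throughout, $\FF$ is an infinite field of any characteristic. Our upper bounds apply to finite fields by passing to the algebraic closure, which preserves transversality (see the remark in Section~\ref{subsec:finish}). Given non-zero proper subspaces $T_1,\dots,T_r$ of $\FF^d$, call $p$ a \emph{joint of type $(T_1,\dots,T_r)$} of the families $\cF_1,\dots,\cF_r$ if an invertible affine map takes $0$ to $p$ and each $T_i$ to a member of $\cF_i$.

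\begin{theorem}[Exponents for joints of any type]\label{thm:type}
Let $w_1,\dots,w_r>0$. There is a constant $C$ such that all finite families of flats $\cF_1,\dots,\cF_r$ have at most $C|\cF_1|^{w_1}\cdots|\cF_r|^{w_r}$ joints of type $(T_1,\dots,T_r)$ if and only if the $T_i$ with weights $w_i$ are transverse. In that case one can take $C=C_w$, with $k_i=\dim T_i$.
\end{theorem}

Our main theorem is more general than the upper bound here. It allows varieties, it lets the type change from point to point, and it requires \eqref{eq:BL} only on average. A \emph{variety} is given by a prime ideal of $\FF[x_1,\dots,x_d]$, and points always lie in $\FF^d$. The tangent space $T_pV$ is regarded as a linear subspace of $\FF^d$. The degree of a multiset of varieties is the sum of their degrees, and repeated members are treated as distinct.

\begin{definition}\label{def:joint}
For $i\in[r]$, let $w_i>0$ and let $\cV_i$ be a finite multiset of $k_i$-dimensional varieties. Random varieties $V_1\in\cV_1,\dots,V_r\in\cV_r$ \emph{form a $w$-joint at $p$} if $p$ is always a regular point of each $V_i$ and
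\begin{equation}\label{eq:avg}
\dim U\le\sum_{i=1}^r w_i\,\EE\dim\bigl((U+T_pV_i)/T_pV_i\bigr)\qquad\text{for every subspace }U\subseteq\FF^d.
\end{equation}
We call $p$ a \emph{$w$-joint} if such $V_i$ exist. Its \emph{multiplicity} $\eta^*(p)\ge1$ is defined by
\[
\log\eta^*(p)=\max\sum_{i=1}^r w_iH(V_i),
\]
where the maximum runs over the compact set of all such distributions.
\end{definition}

\begin{theorem}[Brascamp--Lieb joints]\label{thm:main}
The set $\cJ$ of $w$-joints of $\cV_1,\dots,\cV_r$ satisfies
\[
|\cJ|\le\sum_{p\in\cJ}\eta^*(p)\le C_w\prod_{i=1}^r(\deg\cV_i)^{w_i}.
\]
If $\sum_i w_i(d-k_i)=d$, then $C_w$ is the smallest possible constant in the second inequality, even for flats.
\end{theorem}

Two examples show how this compares with Theorem~\ref{thm:CY}.

\begin{example}\label{ex:hyper}
Every subspace $U$ projects isomorphically onto some set $I$ of $\dim U$ coordinates, and then $\dim((U+T_e)/T_e)\ge|e\cap I|$. Hence the $T_e$ are transverse when weighted by a fractional edge cover. So at an $\cH$-joint we may take $V_i=F_{e_i}$, which gives $\eta^*(p)\ge\eta(p)\prod_i2^{w_iH(e_i)}$. Thus Theorem~\ref{thm:main} contains Theorem~\ref{thm:CY}, including its constant.
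\end{example}

\begin{example}
Take $N$ two-dimensional flats in $\FF^5$. Count the points $p$ lying on five of them in general position, in the following sense: any two meet only at $p$, any three span $\FF^5$, and no $2$-flat through $p$ meets all five in lines. For $\dim U=1,2,3,4,5$, the sum $\sum_j\dim(U\cap T_j)$ over the five directions is at most $1,4,6,7,10$, respectively. So \eqref{eq:BL} holds with $c_j=1/3$. Theorem~\ref{thm:main} with $r=1$ and $w_1=5/3$ shows that there are at most $120^{2/3}(N/10)^{5/3}$ such points. The exponent is optimal by the construction in Section~\ref{subsec:necessary}. No three of the five flats are coordinate flats in a common basis, so applying Theorem~\ref{thm:CY} to them gives only $O(N^2)$.
\end{example}

\subsection{The constant for simple joints}
Chao and Yu leave open whether their constant is optimal for $|\cJ|$ itself. The basic test case is that of multijoints. Let $\kappa_d$ be the smallest constant such that
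\[
|\cJ|^{d-1}\le\kappa_d\,|\cL_1|\cdots|\cL_d|
\]
for the multijoints of any $d$ families of lines in $\RR^d$. Yu and Zhao proved $\kappa_d\le d!$, which is also what Theorem~\ref{thm:CY} gives. They conjectured that $\kappa_3=2$, and that optimal configurations are induced by generic hyperplanes \cite[Section 3]{YZ23}. For configurations induced by generic planes, the value $2$ is correct by the rainbow triangle theorem of \cite{CYent}. In general, both conjectures fail.

\begin{theorem}\label{thm:multi}
We have $\kappa_3\ge4$, and $\kappa_d\ge(d-1)!$ for all $d\ge3$. These bounds are approached by configurations in which all the families are arbitrarily large.
\end{theorem}

So the constant $d!^{1/(d-1)}$ for simple multijoints is within a factor $d^{1/(d-1)}$ of the truth, and this factor tends to $1$. We do not determine $\kappa_d$ exactly. Nor do we determine the best constant in Theorem~\ref{thm:main} when $\sum_iw_i(d-k_i)>d$.

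\subsection{Proof strategy}
As in \cite{YZ23,TYZ22,CY24}, we compare the vanishing orders of a polynomial at different points after shifting them by a \emph{handicap}. Chao and Yu record the resulting conditions at a joint as a set of monomials and apply the Loomis--Whitney inequality to it. This is the step that needs a common basis.

We instead attach to each point a translation-invariant space $G_p$ of polynomials, spanned by leading Taylor forms. It depends on neither coordinates nor the varieties, and the handicap can be chosen by maximizing a single potential. The main work is to prove a Brascamp--Lieb inequality, with constant $1$, between $\dim G_p$ and the dimensions of the restrictions of $G_p$ to subspaces. To make an induction possible, we strengthen this to a Pl\"unnecke-type inequality, Theorem~\ref{thm:plunnecke}.

The last step follows \cite{CY24}. It passes through the following extension of their geometric Shearer inequality, where $I$ denotes mutual information.

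\begin{theorem}\label{thm:entropy}
Let $(p,V_1,\dots,V_r)$ be a finitely supported random tuple such that, conditioned on any value of $p$, the $V_i$ form a $w$-joint at $p$. Then
\[
H(p)\le\sum_{i=1}^r w_i\bigl(I(p;V_i)+\EE\log\deg V_i\bigr)+\log C_w.
\]
\end{theorem}

\subsection*{Paper organization}
Section~\ref{sec:tools} collects facts about entropy and tensor powers. Section~\ref{sec:key} states a key inequality and deduces Theorems~\ref{thm:entropy} and~\ref{thm:main}, and Section~\ref{sec:proof} proves that inequality. Section~\ref{sec:constructions} gives the constructions for Theorems~\ref{thm:type} and~\ref{thm:multi}. Section~\ref{sec:nonlinear} gives an application to polynomial maps.

\section{Toolbox}\label{sec:tools}

\subsection{Entropy}
Besides $I(p;V)=H(p)-H(p\mid V)=H(V)-H(V\mid p)$, we use only Gibbs' inequality. It says that if $\xi$ takes values in a finite set $S$, and $x_s\ge0$ satisfy $\sum_{s\in S}x_s\le A$, then
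\begin{equation}\label{eq:gibbs}
H(\xi)+\EE\log x_\xi\le\log A.
\end{equation}

\subsection{Magnification ratios}
Let a group $\Gamma$ act linearly on a finite-dimensional space $M$. For a subspace $K$ of such a representation, we write $|K|$ for its dimension and $\Gamma K$ for the smallest invariant subspace containing it. If $K\ne0$, its \emph{magnification ratio} is
\[
D_\Gamma(K)=\min_{0\ne X\subseteq K}\frac{|\Gamma X|}{|X|},
\]
where $X$ runs over subspaces. Suppose that $M$ is filtered by invariant subspaces and that $X\subseteq M$ has graded pieces $X_a$. The graded pieces of $\Gamma X$ contain the $\Gamma X_a$, so
\begin{equation}\label{eq:graded}
|X|=\sum_a|X_a|,\qquad|\Gamma X|\ge\sum_a|\Gamma X_a|.
\end{equation}

\begin{lemma}\label{lem:tensor}
For $i\in[N]$, let $\Gamma_i$ act on $M_i$ and let $0\neq K_i\subseteq M_i$. Put $\Gamma=\prod_i\Gamma_i$ and $K=\bigotimes_iK_i$.
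\begin{enumerate}
\item[(a)] We have $D_\Gamma(K)\ge\prod_iD_{\Gamma_i}(K_i)$.
\item[(b)] If $|\Gamma_iK_i|-|\Gamma_iX|\le\nu_i(|K_i|-|X|)$ for all $i$ and all $X\subseteq K_i$, then $|\Gamma K|-|\Gamma X|\le\nu_1\cdots\nu_N(|K|-|X|)$ for all $X\subseteq K$.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to treat $N=2$. A complete flag in $K_2$ gives a $\Gamma_1$-invariant filtration of $M_1\otimes K_2$ whose graded pieces are copies of $M_1$. The graded pieces of $X\subseteq K$ lie in $K_1$, so \eqref{eq:graded} gives
\[
|\Gamma_1X|\ge D_{\Gamma_1}(K_1)|X|,
\]
and, under the hypothesis of (b),
\[
|\Gamma_1K_1\otimes K_2|-|\Gamma_1X|\le\nu_1(|K|-|X|).
\]
Now repeat the argument for $\Gamma_1X\subseteq\Gamma_1K_1\otimes K_2$, with the roles of the two factors exchanged.
\end{proof}

Next fix a non-zero subspace $L\subseteq M$. For $\lambda>0$ and $N\ge1$, consider the function $Y\mapsto\lambda^N|Y|-|\Gamma^NY|$ on subspaces of $L^{\otimes N}$. It is supermodular, since $\Gamma^N(X+Y)=\Gamma^NX+\Gamma^NY$ and $\Gamma^N(X\cap Y)\subseteq\Gamma^NX\cap\Gamma^NY$. Hence a sum of maximizers is a maximizer, and there is a unique largest maximizer $Y=Y_N(\lambda)$. Comparing $Y$ with $0$ and with $X+Y$ gives
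\begin{align}
|\Gamma^NY|&\le\lambda^N|Y|,\label{eq:Ysmall}\\
|\Gamma^NX|&\ge\lambda^N|(X+Y)/Y|\qquad\text{for all }X\subseteq L^{\otimes N}.\label{eq:Ylarge}
\end{align}
By uniqueness, $Y$ is preserved by every automorphism of $M^{\otimes N}$ that commutes with $\Gamma^N$ and preserves $L^{\otimes N}$.

\begin{lemma}[Threshold]\label{lem:threshold}
There is $\theta\ge1$ such that, as $N\to\infty$, the ratio $|Y_N(\lambda)|/|L|^N$ tends to $0$ if $\lambda<\theta$ and to $1$ if $\lambda>\theta$.
\end{lemma}

\begin{proof}
We build a filtration $0=L_0\subsetneq\dots\subsetneq L_h=L$ of Harder--Narasimhan type. Given $L_{a-1}$, choose $L_a$ with $L_{a-1}\subsetneq L_a\subseteq L$ to minimize
\[
\lambda_a=\frac{|\Gamma L_a|-|\Gamma L_{a-1}|}{|L_a|-|L_{a-1}|}.
\]
The space $L_{a+1}$ was a candidate at step $a$, and its ratio there is a weighted average of $\lambda_a$ and $\lambda_{a+1}$. Therefore $1\le\lambda_1\le\dots\le\lambda_h$. Since $\lambda_a>0$, we have $L\cap\Gamma L_{a-1}=L_{a-1}$. So $K_a=L_a/L_{a-1}$ embeds in $M_a=\Gamma L_a/\Gamma L_{a-1}$. By construction, $|M_a|=\lambda_a|K_a|$ and $D_\Gamma(K_a)=\lambda_a$.

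By choosing complements, identify $\Gamma L$ with $\bigoplus_aM_a$ as a vector space in such a way that $L=\bigoplus_aK_a$. For $\ba\in[h]^N$, let $K_\ba$ and $M_\ba$ be the corresponding tensor products, and let $\lambda_\ba=\prod_i\lambda_{a_i}$. The group $\Gamma^N$ maps $M_\ba$ into the sum of the $M_{\mathbf b}$ with $\mathbf b\le\ba$ coordinatewise. Define
\[
\log\theta=\sum_a\frac{|K_a|}{|L|}\log\lambda_a,\qquad Z_\tau=\bigoplus_{\lambda_\ba\le\tau^N}K_\ba\quad(\tau>0).
\]
By the law of large numbers, $|Z_\tau|/|L|^N$ tends to $0$ if $\tau<\theta$ and to $1$ if $\tau>\theta$. Write $Y=Y_N(\lambda)$.

Suppose that $\theta<\tau<\lambda$. The index set defining $Z_\tau$ is closed downwards, so $|\Gamma^NZ_\tau|\le\tau^N|Z_\tau|$. As $Y$ is a maximizer, $\lambda^N|Y|\ge(\lambda^N-\tau^N)|Z_\tau|$. Hence $|Y|/|L|^N\to1$.

Suppose that $\lambda<\tau<\theta$. The lexicographic order on $[h]^N$ gives an invariant filtration of $(\Gamma L)^{\otimes N}$, in which $Y$ has graded pieces $Y_\ba\subseteq K_\ba$. By \eqref{eq:Ysmall}, \eqref{eq:graded} and Lemma~\ref{lem:tensor}(a),
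\[
\lambda^N|Y|\ge|\Gamma^NY|\ge\sum_\ba\lambda_\ba|Y_\ba|\ge\tau^N(|Y|-|Z_\tau|).
\]
Hence $|Y|\le|Z_\tau|+(\lambda/\tau)^N|L|^N=o(|L|^N)$.
\end{proof}

\section{Key inequality}\label{sec:key}

The next statement is modeled on \cite[Theorem 3.1]{CY24}. Here a single choice of numbers serves all varieties and all transverse families at once.

\begin{theorem}\label{thm:key}
Let $\mu$ be a probability distribution with finite support $P\subseteq\FF^d$. There are numbers $b_p(T)\in[0,1]$, indexed by points $p\in P$ and subspaces $T\subseteq\FF^d$, with the following properties.
\begin{enumerate}
\item If $T_1,\dots,T_m$ with weights $c_1,\dots,c_m$ are transverse and $c=\sum_jc_j>1$, then for all $p\in P$,
\[
\prod_{j=1}^m b_p(T_j)^{c_j}\ge\left(\frac{\mu(p)}{d!}\right)^{c-1}.
\]
\item If $V$ is a $k$-dimensional variety with set of regular points $V_{\rm reg}$, then
\[
\sum_{p\in P\cap V_{\rm reg}}b_p(T_pV)\le\frac{\deg V}{k!}.
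\]
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:entropy} assuming Theorem~\ref{thm:key}]
Taking $U=\FF^d$ in \eqref{eq:avg} shows that $|w|>1$. Let $\mu$ be the distribution of $p$. For each value $q$ of $p$, give $T_qV$ the weight $w_i\PP(V_i=V\mid p=q)$, for all $i$ and $V$ for which this is positive. This family is transverse and has total weight $|w|$. Taking logarithms in (1) and averaging over $q$, we get
\[
(|w|-1)(H(p)+\log d!)\ge\sum_iw_i\,\EE[-\log b_p(T_pV_i)].
\]
Now condition on $V_i$ and apply \eqref{eq:gibbs} with (2). This gives
\[
\EE[-\log b_p(T_pV_i)]\ge H(p\mid V_i)-\EE\log\deg V_i+\log k_i!.
\]
Substituting $H(p\mid V_i)=H(p)-I(p;V_i)$ and rearranging proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming Theorem~\ref{thm:entropy}]
Let $P\subseteq\cJ$ be finite and non-empty. Draw $p\in P$ with probability proportional to $\eta^*(p)$, and then draw the $V_i$ from a distribution attaining $\eta^*(p)$. By Theorem~\ref{thm:entropy},
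\[
\log\sum_{q\in P}\eta^*(q)=H(p)+\sum_iw_iH(V_i\mid p)\le\sum_iw_i\bigl(H(V_i)+\EE\log\deg V_i\bigr)+\log C_w.
\]
By \eqref{eq:gibbs}, we have $H(V_i)+\EE\log\deg V_i\le\log\deg\cV_i$. Since $P$ was arbitrary, the upper bound follows.

For optimality we use the configuration of \cite{CY24}. Take $m$ generic hyperplanes, and let $\cV_i$ consist of their $(d-k_i)$-fold intersections. At a $d$-fold intersection $p$, choose $V_i$ uniformly among the $\binom d{k_i}$ members of $\cV_i$ through $p$. As in Example~\ref{ex:hyper}, the $i$-th expectation in \eqref{eq:avg} is at least $\frac{d-k_i}{d}\dim U$. So if $\sum_iw_i(d-k_i)=d$, then \eqref{eq:avg} holds, and
\[
\frac{\sum_p\eta^*(p)}{\prod_i|\cV_i|^{w_i}}\ge\binom md\prod_i\left(\binom d{k_i}\Big/\binom m{d-k_i}\right)^{w_i}\longrightarrow C_w\qquad\text{as }m\to\infty.\qedhere
\]
\end{proof}

\section{Proof of the key inequality}\label{sec:proof}

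\subsection{Spaces of leading forms}
Fix $\mu$, its support $P$, and a positive integer $n$. Let $R_n$ be the space of polynomials on $\FF^d$ of degree at most $n$. We write $\mult(g,p)$ for the vanishing order of $g$ at $p$, and $g_p^{[s]}$ for the homogeneous part of degree $s$ of $x\mapsto g(p+x)$. For a handicap $\alpha\in\ZZ^P$, put
\[
R(\alpha)=\{g\in R_n\mid\mult(g,p)\ge\alpha_p\text{ for all }p\in P\}.
\]
For $t\in\ZZ$, let $\alpha+t$ be the result of adding $t$ to every coordinate. Define
\[
G_p^s=\{g_p^{[s]}\mid g\in R(\alpha+s-\alpha_p)\},\qquad G_p=\bigoplus_{s=0}^nG_p^s.
\]
These spaces are a variant of the priority-order construction in \cite{TYZ22}. Leading terms at several points are also used in the theory of multipoint Okounkov bodies; see \cite{JL}. We need three properties of $G_p$.

\begin{lemma}[Invariance]\label{lem:invariant}
Each $G_p$ is invariant under translations.
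\end{lemma}

\begin{proof}
Define the Hasse derivatives by $g(x+y)=\sum_\gamma\mathsf H^\gamma g(x)y^\gamma$. It suffices to show that they preserve $G_p$. If $|\gamma|>s$, then $\mathsf H^\gamma$ kills $G_p^s$. Otherwise let $g\in R(\alpha+s-\alpha_p)$. The operator $\mathsf H^\gamma$ lowers each vanishing order by at most $|\gamma|$, so $\mathsf H^\gamma g\in R(\alpha+s-|\gamma|-\alpha_p)$. Therefore $\mathsf H^\gamma(g_p^{[s]})=(\mathsf H^\gamma g)_p^{[s-|\gamma|]}$ lies in $G_p^{s-|\gamma|}$.
\end{proof}

\begin{lemma}[Restriction]\label{lem:restrict}
For every $k$-dimensional variety $V$ and every handicap,
\[
\sum_{p\in P\cap V_{\rm reg}}\dim\bigl(G_p|_{T_pV}\bigr)\le\frac{\deg V}{k!}\,n^k+O_{V,P}(n^{k-1}).
\]
\end{lemma}

\begin{proof}
For $p\in P$, fix a polynomial $u_p$ of degree less than $|P|$ that equals $1$ at $p$ and $0$ on the rest of $P$. For each $p\in P\cap V_{\rm reg}$ and each $s$, choose polynomials $g\in R(\alpha+s-\alpha_p)$ whose forms $g_p^{[s]}$ restrict to a basis of $G_p^s|_{T_pV}$. Say that the products $u_pg$ have \emph{center} $p$ and \emph{level} $t=s-\alpha_p$. Such a product vanishes to order at least $\alpha_p+t$ at $p$, where its part of degree $s$ is $g_p^{[s]}$. It vanishes to order greater than $\alpha_q+t$ at every other $q\in P$.

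Let $f$ be a non-trivial linear combination of all these products. Let $t$ be the lowest level that occurs in $f$, let $p$ be a center that occurs at this level, and put $s=\alpha_p+t$. Every term with a different center or level vanishes to order greater than $s$ at $p$. So $\mult(f,p)=s$, and $f_p^{[s]}$ is non-zero on $T_pV$. At a regular point the tangent cone equals the tangent space, so $f$ is not in the ideal of $V$.

The number of products is therefore at most the dimension of $R_{n+|P|}$ modulo that ideal. The Hilbert polynomial of $V$ gives the stated bound.
\end{proof}

\begin{lemma}[Choice of handicap]\label{lem:handicap}
There is a handicap for which $\dim G_p\ge\mu(p)\binom{n+d}d$ for all $p\in P$.
\end{lemma}

\begin{proof}
Put $B=\binom{n+d}d$ and
\[
\Phi(\alpha)=\sum_{t>0}\dim R(\alpha+t)-\sum_{t\le0}\bigl(B-\dim R(\alpha+t)\bigr).
\]
Only finitely many terms are non-zero, and $\Phi(\alpha+1)=\Phi(\alpha)-B$. Let $\mathbf 1_p\in\ZZ^P$ be the indicator of $p$. The map $g\mapsto g_p^{[\alpha_p+t]}$ on $R(\alpha+t)$ has kernel $R(\alpha+\mathbf 1_p+t)$, where parts of negative degree are zero. Summing over $t$ gives
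\[
\dim G_p=\Phi(\alpha)-\Phi(\alpha+\mathbf 1_p).
\]

The potential $\Phi(\alpha)+B\sum_p\mu(p)\alpha_p$ is unchanged by $\alpha\mapsto\alpha+1$. Among handicaps with $\max_p\alpha_p=0$ we have $0\le\Phi(\alpha)\le nB$, so the potential tends to $-\infty$ as $\min_p\alpha_p\to-\infty$. It therefore attains its maximum over $\ZZ^P$ at some $\alpha$. Comparing $\alpha$ with $\alpha+\mathbf 1_p$ gives $\dim G_p\ge B\mu(p)$.
\end{proof}

\subsection{A Pl\"unnecke-type inequality}
Let $W$ be a non-zero finite-dimensional vector space. A \emph{$W$-system} on a finite-dimensional space $M$ consists of an abelian group $\Gamma_W$ acting linearly on $M$, together with a subgroup $\Gamma_T$ for each subspace $T\subseteq W$, such that $\Gamma_{S+T}=\Gamma_S\Gamma_T$. In particular, $S\subseteq T$ implies $\Gamma_S\subseteq\Gamma_T$. We do not require $\Gamma_0$ to be trivial. We abbreviate $\Gamma_TK$ to $TK$ and $D_{\Gamma_T}$ to $D_T$. The groups $\Gamma_T^N$ form a $W$-system on $M^{\otimes N}$, for which we use the same notation.

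Call subspaces $T_1,\dots,T_m\subseteq W$ with weights $\sigma_j\ge0$ \emph{spanning} if
\begin{equation}\label{eq:spanning}
\sum_j\sigma_j\bigl(\dim T_j-\dim(T_j\cap U)\bigr)\ge\dim W-\dim U\qquad\text{for every subspace }U\subseteq W.
\end{equation}

\begin{theorem}\label{thm:plunnecke}
Suppose that the $T_j$ with weights $\sigma_j$ are spanning. Then for every $W$-system on $M$ and every non-zero subspace $K\subseteq M$,
\[
D_W(K)\le\prod_{j=1}^m\left(\frac{|T_jK|}{|K|}\right)^{\sigma_j}.
\]
\end{theorem}

For coordinate subspaces, this is a linear counterpart of Pl\"unnecke's inequality with different summands \cite{Ruz89,GMR}; see \cite{Lec14} for other linear analogues. We use the induction on critical subspaces from \cite{BCCT08,BCCT10}. Passing to extremal subobjects and taking tensor powers are familiar from sumset theory \cite{Ruz89,Pet12}.

\begin{proof}
We induct on $\dim W$. For fixed $T_j$, condition \eqref{eq:spanning} consists of finitely many distinct inequalities, so it defines a polyhedron in $\RR_{\ge0}^m$. The logarithm of the claimed bound is linear in $\sigma$ with non-negative coefficients. It therefore suffices to prove the theorem, for all systems, when $\sigma$ is a vertex.

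Suppose first that \eqref{eq:spanning} is strict whenever $0\ne U\ne W$. Then the only non-trivial constraints that can be tight are $\sigma_j\ge0$ and the one for $U=0$. So exactly one $\sigma_j$ is non-zero. Taking $U=T_j$ gives $T_j=W$, and taking $U=0$ gives $\sigma_j\ge1$. The theorem is then immediate. This case includes $\dim W=1$.

Otherwise, fix $0\ne U\ne W$ for which equality holds in \eqref{eq:spanning}, and put $S_j=T_j\cap U$. Subtracting this equality from the inequalities for subspaces of $U$ shows that the $S_j$ with weights $\sigma_j$ are spanning in $U$. The inequalities for subspaces containing $U$ show that the $(T_j+U)/U$ are spanning in $W/U$. A $W$-system restricts to a $U$-system, and it gives a $W/U$-system by $T/U\mapsto\Gamma_T$. So the induction hypothesis applies to both families. Put
\[
\Delta=D_W(K),\qquad\rho=4\ln(1+|M|),\qquad|\sigma|=\sum_j\sigma_j.
\]

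\emph{Step 1: passing to a subquotient.}
For a subspace $K'\subseteq K$ and a $\Gamma_W$-invariant subspace $Q\subseteq M$, let $\ell=|(UK'+Q)/Q|$. Choose $(K',Q)$ to minimize
\[
\frac{|K|-|K'|}{|K|}+\frac{|Q|}{\Delta|K|}+\frac2\rho\ln(1+\ell).
\]
The value at $(K,0)$ is at most $1/2$. If $\ell=0$, then $WK'\subseteq Q$, so $|Q|\ge\Delta|K'|$ and the value is at least $1$. Thus the minimizer has $\ell\ge1$.

We now work in $M/Q$. Let $K_1$ be the image of $K'$, and let $L=UK_1$, so that $|L|=\ell$. Put $\nu=\rho\ell/|K|$. Lowering $\ell$ by $t$ lowers the last term of the minimized expression by at least $2t/(\rho(1+\ell))\ge t/(\rho\ell)$. For $X\subseteq K_1$, we may replace $K'$ by the preimage of $X$ in $K'$. Minimality then gives
\begin{equation}\label{eq:first}
|L|-|UX|\le\nu(|K_1|-|X|)\qquad\text{for all }X\subseteq K_1.
\end{equation}
For $X\subseteq L$, we may instead replace $Q$ by the preimage of $WX$. This raises $|Q|$ by $|WX|$ and lowers $\ell$ by at least $|X|$. Hence $|WX|/(\Delta|K|)\ge|X|/(\rho\ell)$, that is,
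\begin{equation}\label{eq:second}
D_W(L)\ge\Delta/\nu.
\end{equation}

Let $\theta_j$ and $Y_{j,N}(\lambda)\subseteq L^{\otimes N}$ be given by Lemma~\ref{lem:threshold} for the group $\Gamma_{T_j}$ and the subspace $L$. The group $\Gamma_U^N$ preserves $L^{\otimes N}$ and commutes with $\Gamma_{T_j}^N$, so it preserves $Y_{j,N}(\lambda)$.

\emph{Step 2: induction in $W/U$.}
Fix $\lambda_j>\theta_j$ and let $Z=\bigcap_jY_{j,N}(\lambda_j)$. For large $N$ we have $|Z|\ge\ell^N/2$. By invariance and \eqref{eq:Ysmall},
\[
|(T_j+U)Z|\le|T_jY_{j,N}(\lambda_j)|\le\lambda_j^N\ell^N.
\]
Lemma~\ref{lem:tensor}(a) and the induction hypothesis give
\[
D_W(L)^N\le D_W(Z)\le\prod_j(2\lambda_j^N)^{\sigma_j}.
\]
Take $N$-th roots, let $N\to\infty$, and then let $\lambda_j\to\theta_j$. Together with \eqref{eq:second}, this yields
\begin{equation}\label{eq:quotient}
\Delta\le\nu\prod_j\theta_j^{\sigma_j}.
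\end{equation}

\emph{Step 3: induction in $U$.}
Now fix $0<\lambda_j<\theta_j$ and let $Y=\sum_jY_{j,N}(\lambda_j)$. For large $N$ we have $|Y|\le\ell^N/4$. The quotient $L^{\otimes N}/Y$ carries a $U$-system. Let $\bar K$ be the image of $K_1^{\otimes N}$ in it. We have $S_jK_1\subseteq L$ and $|T_jS_jK_1|=|T_jK_1|\le|T_jK|$. So \eqref{eq:Ylarge}, applied to $(S_jK_1)^{\otimes N}$, gives
\begin{equation}\label{eq:Sj}
|S_j\bar K|\le(|T_jK|/\lambda_j)^N.
\end{equation}

Put $\beta=\frac14(\ell/|K|)^N$. Let $X\subseteq\bar K$ be maximal subject to $|UX|\le\beta|X|$, and let $X'$ be a complement of $X$ in $\bar K$. The preimage $\tilde X$ of $X$ in $K_1^{\otimes N}$ has codimension $|X'|$, and
\[
|U\tilde X|\le|UX|+|Y|\le\beta|K|^N+\ell^N/4=\ell^N/2.
\]
By \eqref{eq:first} and Lemma~\ref{lem:tensor}(b), it follows that
\[
|X'|\ge\frac{\ell^N}{2\nu^N}=\frac12\left(\frac{|K|}\rho\right)^N>0.
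\]
Moreover $D_U(X')>\beta$, since a non-zero subspace of $X'$ with ratio at most $\beta$ could be added to $X$. The induction hypothesis for $X'$, combined with \eqref{eq:Sj}, gives
\[
\frac14\left(\frac\ell{|K|}\right)^N\le\prod_j\left(\frac{|S_j\bar K|}{|X'|}\right)^{\sigma_j}\le2^{|\sigma|}\prod_j\left(\frac{\rho\,|T_jK|}{\lambda_j|K|}\right)^{N\sigma_j}.
\]
Take $N$-th roots and limits as before. Since $\nu=\rho\ell/|K|$, combining the result with \eqref{eq:quotient} gives
\begin{equation}\label{eq:logloss}
D_W(K)\le\bigl(4\ln(1+|M|)\bigr)^{|\sigma|+1}\prod_j\left(\frac{|T_jK|}{|K|}\right)^{\sigma_j}.
\end{equation}

\emph{Step 4: removing the logarithm.}
We have proved \eqref{eq:logloss} for every $W$-system, so we may apply it to $K^{\otimes N}\subseteq M^{\otimes N}$. The left side is then at least $D_W(K)^N$ by Lemma~\ref{lem:tensor}(a). The product on the right is raised to the power $N$, while the factor in front of it grows only polynomially in $N$. Taking $N$-th roots and letting $N\to\infty$ completes the induction.
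\end{proof}

\subsection{Completing the proof}\label{subsec:finish}
The following consequence takes the place of the Loomis--Whitney step in \cite{CY24}. Over $\mathbb C$, it is related to the entropy inequalities for bosonic systems in \cite{DT24}.

\begin{lemma}\label{lem:local}
Let $G\subseteq R_n$ be a non-zero translation-invariant subspace, and put $b(T)=\dim(G|_T)/(n+1)^{\dim T}\le1$. If $T_1,\dots,T_m$ with weights $c_j$ are transverse and $c=\sum_jc_j>1$, then
\[
b(\FF^d)^{c-1}\le\prod_jb(T_j)^{c_j}.
\]
\end{lemma}

\begin{proof}
With $\sigma_j=c_j/(c-1)$, condition \eqref{eq:BL} becomes
\begin{equation}\label{eq:packing}
\sum_j\sigma_j\dim(T_j\cap U)\le\dim U\qquad\text{for all }U.
\end{equation}
Call $U$ \emph{tight} if equality holds. The left side is supermodular in $U$, so sums of tight subspaces are tight, and there is a largest tight subspace $U_0$. If $U_0\ne\FF^d$, add to the family a one-dimensional subspace not contained in $U_0$, with the largest weight that preserves \eqref{eq:packing}. As the two sides take finitely many values, some subspace containing the new line becomes tight. Also $U_0$ stays tight, so the largest tight subspace grows.

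After at most $d$ such steps, the enlarged family satisfies $\sum_j\sigma_j\dim T_j=d$. Subtracting \eqref{eq:packing} from this equation shows that it is spanning.

Let $\Gamma_T=T$ act by translations on the dual space $M=G^*$, and let $K$ be spanned by evaluation at $0$. Then $K\ne0$, because $G$ is non-zero and translation-invariant. The space $TK$ is spanned by the evaluations at points of $T$, so $|TK|=\dim(G|_T)$. Since $|K|=1$, Theorem~\ref{thm:plunnecke} reads
\[
\dim G\le\prod_j\dim(G|_{T_j})^{\sigma_j}.
\]
Dividing by $(n+1)^d$ gives $b(\FF^d)\le\prod_jb(T_j)^{\sigma_j}$. Drop the factors of the added lines, which are at most $1$, and raise both sides to the power $c-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:key}]
For each $n$, take the handicap from Lemma~\ref{lem:handicap} and put
\[
b_p^{(n)}(T)=\frac{\dim(G_p|_T)}{(n+1)^{\dim T}}\in[0,1].
\]
Then $b_p^{(n)}(\FF^d)\ge\mu(p)/d!$. By Lemmas~\ref{lem:invariant} and~\ref{lem:local}, these numbers satisfy (1). By Lemma~\ref{lem:restrict}, they satisfy (2) for each fixed $V$ up to an error that tends to $0$. By Tychonoff's theorem, the sequence $(b^{(n)})_n$ has a cluster point $b$ in the product topology. Each instance of (1) or (2) is a non-strict inequality for a continuous function of finitely many coordinates, so $b$ satisfies all of them.
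\end{proof}

\begin{remark}
Suppose that the $T_j$ are defined over a finite field. Over the algebraic closure, the left side of \eqref{eq:BL} minus the right side is supermodular in $U$, so it has a unique largest maximizer. This subspace is Galois-invariant, and hence defined over the finite field. So \eqref{eq:BL} holds over the closure whenever it holds over the finite field.
\end{remark}

\section{Constructions}\label{sec:constructions}

\subsection{Necessity of the dimension condition}\label{subsec:necessary}

\begin{proof}[Proof of Theorem~\ref{thm:type}]
Transversality is preserved by invertible linear maps. So if it holds, every joint of the given type is a $w$-joint, formed by non-random flats, and Theorem~\ref{thm:main} applies.

For the converse, let $U$ be a subspace of dimension $u\geq1$. Let $\pi_i\colon U\to(U+T_i)/T_i$ be the quotient map, and let $u_i$ be its rank. Every point of a finite set $P\subseteq U$ is a joint of the families $\cF_i=\{p+T_i\mid p\in P\}$, and $|\cF_i|=|\pi_i(P)|$. We claim that for each $\varepsilon>0$ there are arbitrarily large $P$ with
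\[
|\pi_i(P)|\le|P|^{u_i/u+\varepsilon}\qquad\text{for all }i.
\]
Given the claim, a bound with exponents $w_i$ forces $u\le\sum_iw_iu_i$, as required.

Choose bases, so that the $\pi_i$ become matrices. Let $S\subseteq\FF$ be a finite set containing $1$ and all their entries. Let $\Lambda_n$ be the additive group generated by the products of $n$ elements of $S$. Then $\pi_i(\Lambda_n^u)\subseteq\Lambda_{n+1}^{u_i}$. Let $a_n$ be the rank of $\Lambda_n$ in characteristic zero, and its dimension over the prime field otherwise. Since $1\le a_n\le(n+1)^{|S|}$, some $n\ge1$ has $a_{n+1}\le(1+\varepsilon/2)a_n$.

In characteristic zero, take $P$ to be a box of large side $t$ in $\Lambda_n^u\cong\ZZ^{ua_n}$. Then $|P|=t^{ua_n}$ and $|\pi_i(P)|=O(t^{u_ia_{n+1}})$, which suffices. In positive characteristic, take $P=\Lambda_n^u$, so that $|\pi_i(P)|\le|P|^{u_ia_{n+1}/(ua_n)}$. Here $|P|\ge|S|$, and $S$ can be chosen as large as we like.
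\end{proof}

\subsection{Multijoints}
Both constructions start from an uncolored configuration in dimension $d-1$. We place a line above each of its crossing points, and we lift each of its curves to many lines. Different lifts of one curve may get different colors, and this freedom lets us make almost every lifted crossing a multijoint. Each multijoint that we count lies on exactly one line from each family, as in the definition in \cite{YZ23}.

\begin{proof}[Proof that $\kappa_3\ge4$]
Let $m\ge2$ and $a_i=3^i$ for $i\in[m]$. Consider the hyperbolas $(u-a_i)(v-a_i)=1$ in $\RR^2$. For $i<j$, the $i$-th and $j$-th hyperbolas meet on the line $u+v=a_i+a_j$. Their crossings are given by
\begin{equation}\label{eq:crossing}
u-a_i=x,\qquad v-a_i=1/x,\qquad u-a_j=-1/x,\qquad v-a_j=-x,
\end{equation}
where $x+1/x=a_j-a_i$. This equation has two positive roots, and neither equals $1$. The sums $a_i+a_j$ are distinct, so there are $m(m-1)$ crossings, each on exactly two hyperbolas.

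The roots $x$, over all pairs $i<j$, generate a free abelian subgroup of $\RR_{>0}$ of finite rank. Let $A$ be a box in this group whose side tends to infinity. Then all but $o(|A|)$ elements $z\in A$ have $zx^{\pm1}\in A$ for every root $x$. For $c\ne0$, define the line
\[
\ell_{i,c}=\{(t,\ c(t-a_i),\ ca_i(t-a_i)+c)\mid t\in\RR\}.
\]
Let $\cL_1$ consist of the lines $\{(u,z,vz)\mid z\in\RR\}$, one for each crossing $(u,v)$, and let
\[
\cL_2=\{\ell_{i,c}\mid i\in[m],\ c\in A\},\qquad\cL_3=\{\ell_{i,c}\mid i\in[m],\ -c\in A\}.
\]

Fix a crossing as in \eqref{eq:crossing}. For $z\ne0$, the point $(u,z,vz)$ lies on $\ell_{i,z/x}$ and on $\ell_{j,-zx}$. The parameters $z/x$ and $-zx$ have opposite signs. So for $(2-o(1))|A|$ values $z\in A\cup(-A)$, one of these lines is in $\cL_2$ and the other is in $\cL_3$. Modulo the direction $(0,1,v)$ of the line from $\cL_1$, their directions are $(1,0,-z/x^2)$ and $(1,0,-zx^2)$. As $x^4\ne1$, the three directions are independent. We obtain $(2-o(1))m(m-1)|A|$ multijoints, and so
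\[
\kappa_3\ge\frac{\bigl(2m(m-1)|A|\bigr)^2}{m(m-1)\,(m|A|)^2}=4\left(1-\frac1m\right).
\]
This already exceeds $2$ for $m=3$, and it tends to $4$ as $m\to\infty$.
\end{proof}

\begin{proof}[Proof that $\kappa_d\ge(d-1)!$]
Let $m\ge d$. Choose algebraically independent real numbers $\tau_i$ for $i\in[m]$ and $s_I$ for $I\in\binom{[m]}{d-2}$. The products $s_I\tau_i$ with $i\notin I$ freely generate an additive group $\Lambda\subseteq\RR$. Define a homomorphism $\chi\colon\Lambda\to\ZZ/(d-1)\ZZ$ by sending $s_I\tau_i$ to the position of $i$ in the increasing order of $I\cup\{i\}$. Let $A\subseteq\Lambda$ be a box whose side is divisible by $d-1$ and tends to infinity. Then $\chi$ takes each value equally often on $A$.

Identify $\RR^{d-1}$ with the monic polynomials of degree $d-1$ in a variable $y$, and write $f_S=\prod_{i\in S}(y-\tau_i)$. Let $\cL_d$ consist of the vertical lines $\{f_S\}\times\RR$ with $|S|=d-1$. For $|I|=d-2$ and $c\in A$, put the line
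\[
\ell_{I,c}=\{((y-t)f_I,\ c+s_It)\mid t\in\RR\}
\]
into $\cL_j$, where $j\in[d-1]$ is congruent to $\chi(c)$.

Fix $S$ with $|S|=d-1$. For each $i\in S$, the point $(f_S,z)$ lies on $\ell_{S\setminus\{i\},c_i}$, where $c_i=z-s_{S\setminus\{i\}}\tau_i$. For all but $o(|A|)$ values $z\in A$, all the $c_i$ lie in $A$. By the definition of $\chi$, these $d-1$ lines then belong to distinct families. Their directions project to the polynomials $-f_{S\setminus\{i\}}$, which are linearly independent, as one sees by evaluating them at the $\tau_i$. Together with the vertical line, they form a multijoint. This gives $(1-o(1))\binom m{d-1}|A|$ multijoints, so
\[
\kappa_d\ge\frac{(d-1)^{d-1}\binom m{d-1}^{d-2}}{\binom m{d-2}^{d-1}}\longrightarrow(d-1)!\qquad\text{as }m\to\infty.\qedhere
\]
\end{proof}

In both constructions all the families grow with $m$, so Theorem~\ref{thm:multi} follows.

\section{Application to nonlinear Brascamp--Lieb inequalities}\label{sec:nonlinear}

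Chao and Yu recover Finner's generalized H\"older inequality by applying their theorem to the fibers of coordinate projections. With Theorem~\ref{thm:main}, their argument applies to the fibers of polynomial maps.

\begin{corollary}
Let $\FF$ be algebraically closed. For $i\in[r]$, let $\pi_i\colon\FF^d\to\FF^{d-k_i}$ be a polynomial map whose components have degree at most $\delta_i$. Let $\Omega$ be the set of points at which the differentials of the $\pi_i$ are surjective and their kernels, with weights $w_i$, are transverse. Then all finitely supported functions $f_i\colon\FF^{d-k_i}\to\RR_{\ge0}$ satisfy
\[
\sum_{p\in\Omega}\prod_{i=1}^rf_i(\pi_i(p))^{w_i}\le C_w\prod_{i=1}^r\Bigl(\delta_i^{\,d-k_i}\sum_yf_i(y)\Bigr)^{w_i}.
\]
\end{corollary}

\begin{proof}
By continuity and scaling, we may assume that the $f_i$ take integer values. For each $y$, put $f_i(y)$ copies of every $k_i$-dimensional component of $\pi_i^{-1}(y)$ into $\cV_i$. B\'ezout's inequality gives $\deg\cV_i\le\delta_i^{d-k_i}\sum_yf_i(y)$.

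Let $p\in\Omega$ contribute to the left side. The fiber of $\pi_i$ through $p$ is smooth of dimension $k_i$ at $p$, and its tangent space is the kernel of the differential. Choose $V_i$ uniformly among the copies of the component through $p$. This shows that $\eta^*(p)\ge\prod_if_i(\pi_i(p))^{w_i}$, and Theorem~\ref{thm:main} finishes the proof.
\end{proof}

Johnsrude \cite{Joh26} proved inequalities of this kind on $\ZZ^d$ under the scaling condition $\sum_iw_i(d-k_i)=d$, either on suitable residue classes or assuming the hypothesis on the differentials at every complex point. The corollary needs none of these restrictions and holds in every characteristic. Slavov \cite{Sla26} has conjectured a related inequality whose hypothesis concerns subvarieties instead of tangent spaces. We do not prove that conjecture here.

\end{document}
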